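# Dp-minimal theories have optimal VC-density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in a dp-minimal theory, $n$ uniformly definable subsets of $M^m$ cut $M^m$ into at most $n^{m+o(1)}$ pieces. Equivalently, every definable family with $m$ parameter variables has VC-density at most $m$. This answers a question that arose in work of Dolich–Goodrick–Lippel and Aschenbrenner–Dolich–Haskell–Macpherson–Starchenko and was stated in this form by Guingona. It lowers the bound for the $p$-adic numbers from $2m-1$ to the optimal $m$, and it settles the VC-minimal case. The main tool is a fractional Helly theorem for sparse expanding hypergraphs.

## 1. Introduction

Let $\varphi(x;y)$ be a formula with $|x|=m$. A *$\varphi$-set* is a set $\varphi(M^m;b)$. The *atoms* of a finite family of sets are the nonempty cells of its Venn diagram. Let $\pi^*_\varphi(n)$ be the largest number of atoms of $n$ $\varphi$-sets. By duality,
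$$\limsup_{n\to\infty}\frac{\log\pi^*_\varphi(n)}{\log n}$$
is the VC-density of the family defined by $\varphi$ with $x$ as parameter. Write $\mathrm{vc}^T(m)$ for its supremum over all $\varphi$ with $|x|=m$. If $T$ has infinite models, the formula $\bigvee_i x_i=y$ shows that $\mathrm{vc}^T(m)\ge m$.

The basic problem is to decide when equality holds. Basu and Patel [6] give one proof of the bound "VC-density $\le$ dimension of the parameter space" that covers algebraically closed fields, real closed fields and o-minimal expansions of $\mathbb R$, and they extend it to higher cohomological degrees. Their method needs a suitable cohomology theory. We determine exactly which theories satisfy the classical bound $\mathrm{vc}^T(m)=m$.

### Previous results

- Equality was known for algebraically closed fields [21], o-minimal theories [15], weakly o-minimal theories [3], strongly minimal theories [4] and algebraically closed valued fields [5].
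- For $\mathbb Q_p$ and its subanalytic expansion, the best bound was $2m-1$ [3, Theorem 1.2]. Its optimality was left open there.
- For general VC-minimal theories, equality was known for $m\le2$ [12].
- The bound $n^{m+o(1)}$ was known for nowhere dense graph classes [20]. The bound $n^{1+o(1)}$ for neighbourhoods in monadically dependent graph classes was proved in 2026 [19].

All these examples are *dp-minimal* (the definition is in §2). Dolich, Goodrick and Lippel observed that $\mathrm{vc}^T(1)<2$ implies dp-minimality; see [9] and [3, §1.4]. Both papers leave the converse open, even for $m=1$. It was known when the parameters are restricted to indiscernible sequences [13, 17]. Guingona asks whether $\mathrm{vc}^T(m)\le m$ for every dp-minimal theory, or at least for every VC-minimal theory [12, Open Questions 1.2 and 1.3].

### New results

**Theorem 1.** *Let $T$ be a dp-minimal theory, not necessarily complete, and let $m\ge1$. Let $V$ be $M^m$ or, more generally, a $\emptyset$-definable subset of a power of $M$ that has a $\emptyset$-definable map to $M^m$ with fibres of bounded finite size. For every formula $\varphi(x;y)$ defining subsets of $V$ and every $\varepsilon>0$, there is a constant $C$ such that, in every model of $T$, any $n\ge1$ $\varphi$-sets cut $V$ into at most $Cn^{m+\varepsilon}$ atoms.*

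The $\varepsilon$ cannot be removed in this generality (§8).

**Corollary 2.**

1. *For a complete one-sorted theory $T$ with infinite models, the following are equivalent: $T$ is dp-minimal; $\mathrm{vc}^T(1)<2$; $\mathrm{vc}^T(m)=m$ for all $m$.*
2. *We have $\mathrm{vc}^T(m)=m$ for $\mathbb Q_p$ and its subanalytic expansion, for all dp-minimal valued fields (such as finite extensions of $\mathbb Q_p$, $\mathbb C((t))$ and $\mathbb R((t))$), and for all VC-minimal theories with infinite models. In $\mathbb Q_p$, a definable family with parameter set $X$ has VC-density at most $\dim X$.*
3. *In a monadically dependent class of structures, each formula $\varphi(x;y)$ has $O_{\varphi,\varepsilon}(n^{|x|+\varepsilon})$ types over any $n$ parameter tuples, uniformly over the class.*

The main step is a Helly-type theorem. Let $G\subseteq[n]^r$ be nonempty, and call its elements *edges*. The *$i$-th face* $p_i(c)$ of an edge $c$ consists of the index $i$ and the tuple obtained from $c$ by deleting its $i$-th entry. For $E\subseteq G$, let $\partial E$ be the set of all faces of edges in $E$. For $0<\gamma<1$, call $G$ *$\gamma$-expanding* if
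$$\frac{|\partial E|}{|\partial G|}\ge\left(\frac{|E|}{|G|}\right)^{1-\gamma}\qquad\text{for all }E\subseteq G.$$

**Theorem 3 (sparse fractional Helly theorem).** *Let $T,V,m,\varphi$ be as in Theorem 1. Fix $r>m$, $\gamma\in(0,1)$ and $\eta>0$, and let $n$ be sufficiently large. Suppose $G\subseteq[n]^r$ is $\gamma$-expanding and $X_1,\dots,X_n$ are $\varphi$-sets with*
$$X_{b_1}\cap\dots\cap X_{b_r}\neq\emptyset\qquad\text{for all }(b_1,\dots,b_r)\in G.$$
*Then there are $a\in V$ and $i\in[r]$ such that $a\in X_{b_i}$ for at least $n^{-\eta}|G|$ edges $(b_1,\dots,b_r)$.*

Matoušek [18] derived a fractional Helly theorem for dense hypergraphs from a density bound. We argue in the opposite direction, which requires hypergraphs that may be polynomially sparse.

Section 3 shows that dp-minimality forbids three finite configurations. Section 4 shows that expansion contracts mutual information. Section 5 combines these to prove the one-variable case of Theorem 3, and Section 6 iterates over the coordinates. Section 7 turns a counterexample to Theorem 1 into a counterexample to Theorem 3.

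## 2. Preliminaries

The theory $T$ may be many-sorted. We fix one sort $M$ and call its elements *points*. Parameters may come from any sorts. We may assume $|M|\ge2$ in all models, so that the instances of finitely many formulas are instances of a single formula.

Sequences are *mutually indiscernible over $A$* if each is indiscernible over $A$ together with the others. We call $T$ *dp-minimal* if the following holds in every model: whenever two infinite sequences of tuples are mutually indiscernible over $A$ and $a$ is a point, one of them is indiscernible over $Aa$.

**From now on $T$ is dp-minimal.** We use three standard facts; see [22] for background.

**(F1)** Subadditivity of dp-rank [17]. If $k+1$ infinite sequences are mutually indiscernible over $A$ and $F$ is a set of $k$ points, then one of the sequences is indiscernible over $AF$.

**(F2)** Every formula $\varphi(x;y)$ with $x$ a tuple of point variables is NIP. By compactness, the Sauer–Shelah lemma and the packing lemma [14], there is an integer $D\ge2$ such that, in every model:

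- (a) no $D+1$ $\varphi$-sets have $2^{D+1}$ atoms, and no set of size $D+1$ is shattered by the $\varphi$-sets;
- (b) any $n$ $\varphi$-sets have at most $(n+1)^D$ atoms;
- (c) for every finitely supported probability measure $\nu$ and every $0<\rho\le\frac12$, the $\varphi$-sets can be divided into at most $\rho^{-D}$ classes so that $\nu(X\triangle X')\le\rho$ whenever $X,X'$ are in the same class.

**(F3)** If $|x|=1$ and $J$ is an infinite indiscernible set of points, then each $\varphi$-set contains at most $D$ elements of $J$ or omits at most $D$. This follows from (F2a).

We also use extraction by Ramsey's theorem and compactness. Finitely many infinite sequences can be replaced by sequences that are mutually indiscernible over $A$, with any prescribed infinite index orders. The new sequences satisfy every formula over $A$ that held for all choices of increasing tuples from the old ones.

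Logarithms are natural. The symbols $H$ and $I$ denote Shannon entropy and mutual information.

## 3. Three forbidden configurations

In this section $x$ and $x'$ are single point variables, and infinite configurations are taken in a sufficiently saturated and homogeneous model.

### Grids

**Lemma 3.1.** *For all formulas $\psi(x;y)$ and $\chi(x;z)$ there is $N$ such that no model contains $\psi$-sets $Y_1,\dots,Y_N$, distinct complete $\chi$-types $q_1,\dots,q_N$ over a set $Z$ of parameter tuples, and points $a_{ik}$ $(i,k\le N)$ with*
$$a_{ik}\models q_k,\qquad a_{ik}\in Y_i\setminus\bigcup_{i'<i}Y_{i'}.$$

*Proof.* Suppose there is such a configuration with $N=2^{2t}$. Choose $z\in Z$ on which the types disagree. Select one type from the smaller side and keep only the larger side. Do this $2t$ times. In at least $t$ of the steps the selected type gives $\chi(x;z)$ the same truth value.

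Write $Y_i=\psi(M;b_i)$. After possibly negating $\chi$, we obtain $z_1,\dots,z_t$ such that for all $i,k\le t$ the formula
$$\psi(x;b_i)\wedge\bigwedge_{i'<i}\neg\psi(x;b_{i'})\wedge\chi(x;z_k)\wedge\bigwedge_{k'<k}\neg\chi(x;z_{k'})$$
has a solution. This property passes to subsequences. If $t$ can be arbitrarily large, compactness and extraction give infinite mutually indiscernible sequences $(b_i)$ and $(z_k)$ with the same property. Neither is indiscernible over a solution for $i=k=2$. This contradicts dp-minimality. ∎

### Pairwise independent sets

**Lemma 3.2.** *Let $J$ be an infinite indiscernible set of points. Let $Y$ be a set of points, definable with parameters and disjoint from $J$. Then $Y$ has no infinite subset $L$ such that $J\cup\{a,a'\}$ is an indiscernible set for all $a,a'\in L$.*

*Proof.* Call a finite set $F$ of points *independent* if it is disjoint from $J$ and $J\cup F$ is an indiscernible set. All enumerations of independent sets of a given size have the same type over $J$.

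*The independent sets form a matroid.* For a set $C$, let $p|C$ consist of the formulas over $C$ that hold for all but finitely many elements of $J$. By (F3) this is a complete type. Also by (F3), each of its formulas holds for all but finitely many elements of any indiscernible set containing $J$. If $F$ is independent and $e\models p|JF$, then $e\notin F$ and $F\cup\{e\}$ is independent. Indeed, in any formula over $JF$ we may replace $e$ by almost any element of $J$.

Now let $E,F$ be independent with $|E|=|F|+1$. Extend $J\cup E$ to an indiscernible set that is a disjoint union of $J$ and infinite sets $K_e\ni e$, one for each $e\in E$. The $K_e$ are mutually indiscernible over $J$. By (F1), some $K_e$ is indiscernible over $JF$. Its elements have a common type over $JF$, which must be $p|JF$. So $e\notin F$ and $F\cup\{e\}$ is independent. This is the exchange axiom.

We may therefore speak of rank, span and circuits. These notions are invariant under automorphisms fixing $J$.

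*Construction of skew copies of $L$.* Suppose $L$ exists. By extraction we may assume that $L$ is a sequence in $Y$, indexed by $\mathbb Z$ and indiscernible over $J$. By (F3), the independent subsets of $Y$ have bounded size. So $L$ has finite rank $k$, and $k\ge2$ by hypothesis. By indiscernibility, any $k$ terms of $L$ form a basis of $L$, and any $k+1$ terms form a circuit.

Split an independent set of size $k^2$ into $k$ blocks of size $k$. Map a basis of $L$ onto each block by an automorphism fixing $J$. This gives copies $L_1,\dots,L_k$ of $L$ whose union has rank $k^2$. Since any $k$ terms of $L_i$ span $L_i$, every choice of $k$ terms from each $L_i$ gives an independent set of size $k^2$.

This last property says that certain tuples realize one fixed type over $J$, so it survives extraction. We may thus assume that $L_1,\dots,L_k$ are also mutually indiscernible over $J$.

*The contradiction.* In $L_i$, let $e_i$ be the term of index $0$, let $B_i$ be the set of terms of indices $-k,\dots,-1$, and let $L_i^+$ be the subsequence with nonnegative indices. The set $\{e_1,\dots,e_k\}$ is independent, so it is conjugate over $J$ to a basis of $L$. Hence there is a point $a$ such that $\{e_1,\dots,e_k,a\}$ is a circuit.

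The sequences $L_1^+$ and $L_2^+$ are mutually indiscernible over $JB_1\cdots B_k$. By dp-minimality one of them, say $L_1^+$, is indiscernible over $JB_1\cdots B_ka$. Put
$$F=\{a\}\cup B_2\cup\dots\cup B_k.$$
Then $F$ spans $a,e_2,\dots,e_k$, so it spans $e_1$. By invariance it spans every term of $L_1^+$, and hence all of $L_1$. Thus $F$ spans $L_1\cup\dots\cup L_k$, which gives $k^2\le k(k-1)+1$. This contradicts $k\ge2$. ∎

We need a finite version. Let $\Delta$ be a finite set of parameter-free formulas in point variables. Call a sequence of points *$\Delta$-homogeneous* if each $\delta\in\Delta$ has the same truth value on all tuples of terms with pairwise distinct indices, in any order.

**Lemma 3.3.** *For every $\psi(x;y)$ there are a finite $\Delta$ and an integer $N$ with the following property in every model. If a $\psi$-set contains the points $a_1,\dots,a_N$ (not necessarily distinct) and none of the points $j_1,\dots,j_N$, then for some $s<t$ the sequence $(j_1,\dots,j_N,a_s,a_t)$ is not $\Delta$-homogeneous.*

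*Proof.* Otherwise compactness gives a $\psi$-set $Y$, points $a_1,a_2,\ldots\in Y$ and points $j_1,j_2,\ldots\notin Y$ such that $(a_s,a_t,j_1,j_2,\dots)$ is totally indiscernible whenever $s<t$. Since $a_s\ne j_1$, the terms of each such sequence are distinct. This contradicts Lemma 3.2. ∎

### Subdivided complete bipartite graphs

**Lemma 3.4.** *For every formula $\theta(x,x';z)$ and every $\ell\ge1$ there is $N$ such that no model contains a parameter $z$ and points $x^k_{ij}$ $(0\le k\le\ell;\ i,j\le N)$ satisfying:*

1. *$x^0_{ij}$ depends only on $i$, and $x^\ell_{ij}$ depends only on $j$;*
2. *$\theta(x^k_{ij},x^{k+1}_{ij};z)$ for all $i,j$ and all $k<\ell$;*
3. *$\neg\theta(x^k_{ij},x^{k+1}_{i'j'};z)$ whenever $i\ne i'$, $j\ne j'$ and $k<\ell$.*

*Proof.* Suppose not. The product Ramsey theorem and compactness give such an array indexed by $\mathbb Q\times\mathbb Q$, whose type over $z$ is unchanged when an order automorphism is applied to either index. Put $d_i^k=x^k_{ii}$ and $d_i=(d_i^0,\dots,d_i^\ell)$. The sequence $(d_i)$ is indiscernible over $z$. Let
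$$A=z\cup\{d_i:|i|\ge1\},\qquad K^k=(d_i^k)_{|i|<1}.$$
Consider the statement
$$(*_k)\qquad K^0\text{ is indiscernible over }Ad_0^k.$$

Statement $(*_\ell)$ is true. To see this, apply to the first index alone an order automorphism supported in $(-1,1)$, and use condition 1. Statement $(*_0)$ is false, since the $d_i^0$ are distinct by conditions 2 and 3. It therefore suffices to show that $(*_{k+1})$ implies $(*_k)$.

Assume $(*_{k+1})$. We claim that $K^0$ and $K^{k+1}$ are mutually indiscernible over $A$. For increasing tuples $\bar u,\bar v$ in $(-1,1)$, the type of $(d^0_{\bar u},d^{k+1}_{\bar v})$ over $A$ depends only on how $\bar u$ and $\bar v$ interleave.

Let $W\subseteq(-1,1)$ be an open interval with rational endpoints that contains exactly one entry $u$ of $\bar u$ and exactly one entry $v$ of $\bar v$. We allow $u=v$. Some order automorphism of $\mathbb Q$ maps $W$ onto $(-1,1)$ and $v$ to $0$. It sends all the other indices involved, including those occurring in $A$, outside $(-1,1)$. So $(*_{k+1})$ shows that moving $u$ within $W$ does not change the type. Such moves connect any two interleavings, which proves the claim.

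The formula $\theta(d_0^k,d_i^{k+1};z)$ holds exactly when $i=0$. So $K^{k+1}$ is not indiscernible over $Ad_0^k$. Dp-minimality now gives $(*_k)$. ∎

## 4. Expansion contracts information

In §§4–6 we consider sequences of configurations indexed by $n\to\infty$. The model of $T$ may vary with $n$. All formulas, and the numbers $r\ge2$ and $\gamma$, are fixed. Throughout, $G\subseteq[n]^r$ is $\gamma$-expanding. A set $E\subseteq G$ is *wide* if $|E|\ge n^{-o(1)}|G|$.

**Lemma 4.1.** *Let $c$ be a uniformly random edge of a wide set $E$. Then, uniformly over all finitely valued random variables $w$ jointly distributed with $c$,*
$$\frac1r\sum_{i=1}^r I(w;p_i(c))\le\Big(1-\frac\gamma r\Big)I(w;c)+o(\log n).$$

*Proof.* Put $\kappa=|\partial G|/|G|^{1-\gamma}$. Every nonempty $F\subseteq G$ has a face that belongs to at most $r|F|/|\partial F|\le r|F|^\gamma/\kappa$ of its edges. Assign those edges to that face, delete them, and repeat. This assigns each edge of $F$ to one of its faces, and each face receives at most $r|F|^\gamma/\kappa$ edges.

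Let $k=\lfloor-\log\Pr(c\mid w)\rfloor$. This is a nonnegative integer with $\mathbb Ek\le H(c\mid w)\le r\log n$. Hence
$$H(k)\le1+\log(1+\mathbb Ek)=o(\log n).$$
For each value of $(w,k)$ there are at most $e^{k+1}$ possible edges $c$. Apply the assignment above to each of these sets of edges. We obtain a random face $p=p_\iota(c)$, where the index $\iota$ is a function of $(c,w)$, and
$$H(c\mid p,w)\le H(k)+H(c\mid p,k,w)\le\gamma H(c\mid w)-\log\kappa+o(\log n).$$
Therefore
$$H(p\mid w)\ge(1-\gamma)H(c\mid w)+\log\kappa-o(\log n).$$
Since $E$ is wide, we also have
$$H(p)\le\log|\partial G|=(1-\gamma)H(c)+\log\kappa+o(\log n).$$
Subtracting gives $I(w;p)\le(1-\gamma)I(w;c)+o(\log n)$. As $I(w;c)\le I(w;p)+I(w;c\mid p)$, it follows that
$$I(w;c\mid p)\ge\gamma I(w;c)-o(\log n).$$

On the other hand, $p$ determines $\iota$, so
$$\begin{aligned}
I(w;c\mid p)&=\sum_i\Pr(\iota=i)\,I(w;c\mid p_i(c),\iota=i)\\
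&\le\sum_i I(w;c\mid p_i(c),\iota)\\
&\le\sum_i I(w;c\mid p_i(c))+r\log r.
\end{aligned}$$
Finally, $I(w;c\mid p_i(c))=I(w;c)-I(w;p_i(c))$. Combining these relations proves the lemma. ∎

**Lemma 4.2.** *Suppose a wide set $E$ is coloured so that the edges containing any one face use at most $N$ colours, where $N$ is fixed. Then some colour class is wide.*

*Proof.* Let $w$ be the colour of a uniform edge $c\in E$. Then $I(w;c)=H(w)$ and $I(w;p_i(c))\ge H(w)-\log N$. Lemma 4.1 gives $H(w)=o(\log n)$. Some colour has probability at least $e^{-H(w)}=n^{-o(1)}$. ∎

## 5. The one-variable Helly theorem

**Proposition 5.1.** *Let $\psi(x;y)$ be a formula with $|x|=1$, and let $E\subseteq G$ be wide. Suppose each face $p\in\partial E$ is assigned a $\psi$-set $Y_p$, and each $c\in E$ is assigned a point*
$$a(c)\in Y_{p_1(c)}\cap\dots\cap Y_{p_r(c)}.$$
*Then, along a subsequence, there are a point $a$ and an index $i$ such that $\{c\in E:a\in Y_{p_i(c)}\}$ is wide.*

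*Proof.* The *weight* of a face is the number of edges of $E$ containing it, divided by $|G|$. If the conclusion fails, there is a fixed $\eta>0$ such that, for all large $n$:

> **(S)** For every point $a$, the faces $p$ with $a\in Y_p$ have total weight at most $n^{-\eta}$.

We derive a contradiction in four steps. Take $\Delta$ and $N$ from Lemma 3.3 for $\psi$. Let $\chi(x;z)$ be a formula whose instances include all sets obtained from a formula of $\Delta$ by substituting points for all variables but one.

**Step 1: a measure that no $\chi$-set splits.** We find a wide $E_1\subseteq E$ and a fixed $\zeta>0$ such that the law $\nu$ of $a(c)$, for uniform $c\in E_1$, satisfies
$$\min\{\nu(X),1-\nu(X)\}\le n^{-\zeta}\qquad\text{for every $\chi$-set }X.\tag{1}$$

Take $N_1$ from Lemma 3.1 for $\psi,\chi$, and $D$ from (F2) for $\chi$. Let $\xi>0$ be a small constant. By (F2c) there is a set $Z$ of at most $n^{D\xi}$ parameter tuples with the following property: every $\chi$-set agrees with some $\chi(M;z)$, $z\in Z$, at $a(c)$ for all but $n^{-\xi}|E|$ edges $c\in E$.

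Colour $c\in E$ by the $\chi$-type of $a(c)$ over $Z$. There are $Q\le(n^{D\xi}+1)^D$ colours. Fix $\xi$ so small that $Q^{N_1}\le n^{\eta/2}$ for large $n$.

Call a face *rich* if its edges in $E$ use at least $N_1$ colours. For each rich face $p$, choose points $a_1(p),\dots,a_{N_1}(p)\in Y_p$ with distinct $\chi$-types over $Z$, taken from these colours.

Suppose the rich faces giving one particular sequence of types have total weight greater than $N_1^2n^{-\eta}$. By (S) we can choose among them $p^{N_1},p^{N_1-1},\dots,p^1$, in this order, so that each new set $Y_{p^i}$ avoids all the points attached to the faces already chosen. The points $a_k(p^i)$ then contradict Lemma 3.1.

So the rich faces have total weight at most $N_1^2n^{-\eta/2}$. Deleting all edges with a rich face leaves a wide set. By Lemma 4.2 it contains a wide colour class $E_1$. For $z\in Z$, the truth value of $\chi(a(c);z)$ is constant on $E_1$. Since $|E|/|E_1|=n^{o(1)}$, inequality (1) holds with $\zeta=\xi/2$.

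**Step 2: a sparse definable graph.** Let $\delta\in\Delta$ have $k$ variables. By (1), resampling one coordinate of a $\nu^k$-random tuple changes the value of $\delta$ with probability at most $2n^{-\zeta}$. So two independent such tuples give different values with probability at most $2kn^{-\zeta}$. Comparing with a third, independent tuple shows that any two tuples with law $\nu^k$ give different values with probability at most $4kn^{-\zeta}$.

By a union bound, $N+2$ independent samples from $\nu$ form a $\Delta$-homogeneous sequence except with probability at most $n^{-2\alpha}$, where $\alpha=\zeta/3$. Let $\theta(x,x';\bar j)$ be the formula
$$\text{“}(j_1,\dots,j_N,x,x')\text{ is not $\Delta$-homogeneous.”}$$
It is symmetric in $x,x'$. Fix $\bar j$ such that $\theta(x,x';\bar j)$ has $\nu^2$-measure at most $n^{-2\alpha}$.

Let $E_2$ consist of the edges $c\in E_1$ such that

- $\nu\{x:\theta(a(c),x;\bar j)\}\le n^{-\alpha}$, and
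- no $Y_{p_i(c)}$ contains an entry of $\bar j$.

Markov's inequality and (S) give $|E_2|\ge|E_1|/2$ for large $n$. For $c,c'\in E_2$, write $c\sim c'$ if $\theta(a(c),a(c');\bar j)$ holds, and call $c,c'$ *neighbours*. Then
$$\text{each }c\in E_2\text{ has at most }2n^{-\alpha}|E_2|\text{ neighbours.}\tag{2}$$

Lemma 3.3, applied with all $a_s$ equal, shows that $\sim$ is reflexive. It also shows that among any $N$ edges of $E_2$ with a common face, two are neighbours. For each face, choose a maximal set of pairwise non-neighbouring edges of $E_2$ containing it. This set has fewer than $N$ elements, and every edge of $E_2$ containing the face has a neighbour in it.

We thus obtain maps $f_1,\dots,f_r:E_2\to E_2$ such that $f_i(c)\sim c$, and such that $f_i$ takes fewer than $N$ values on the edges with any given $i$-th face.

**Step 3: a random walk.** Define a Markov chain on $E_2$ as follows. From $c$, choose $i\in[r]$ uniformly and move to a uniform $c'$ with $f_i(c')=f_i(c)$. The uniform measure is stationary, and consecutive states have a common neighbour.

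Let $c_0,c_1,\dots$ be the stationary chain. Data processing and Lemma 4.1 give
$$\begin{aligned}
I(c_0;c_{t+1})&\le\frac1r\sum_iI(c_0;f_i(c_t))\\
&\le\frac1r\sum_iI(c_0;p_i(c_t))+\log N\\
&\le\Big(1-\frac\gamma r\Big)I(c_0;c_t)+o(\log n).
\end{aligned}$$
Since $I(c_0;c_0)\le r\log n$, there is an integer $s\ge1$, independent of $n$, such that
$$I(c_0;c_s)\le\frac\alpha{10}\log n\qquad\text{for large }n.\tag{3}$$

**Step 4: making the endpoints independent.** This step is an entropy form of dependent random choice [11]. It is analogous to finding bounded-length subdivisions in graphs with $n^{1+\varepsilon}$ edges [10].

Let $P=(c_0,\dots,c_{2s})$. Given $P$, sample $w$ afresh from the conditional law of the midpoint $c_s$ given the two endpoints $(c_0,c_{2s})$. Then $(c_0,w,c_{2s})$ has the same law as $(c_0,c_s,c_{2s})$. So the endpoints are independent given $w$, and by (3),
$$I(w;P)=I(w;c_0,c_{2s})\le I(w;c_0)+I(w;c_{2s})\le\frac\alpha5\log n.$$

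Call $P$ *good for $w$* if $\Pr(P\mid w)\le n^{\alpha/2}\Pr(P)$. The random variable $\lambda=\log(\Pr(P\mid w)/\Pr(P))$ has mean $I(w;P)$, and $\mathbb E\max(-\lambda,0)\le\mathbb Ee^{-\lambda}\le1$. By Markov's inequality, $P$ fails to be good with probability at most $\frac25+o(1)$. Fix a value of $w$ for which $P$ is good with conditional probability at least $\frac12$.

Take $N_2$ from Lemma 3.4 for $\theta$ and $\ell=4s$. It does not depend on $n$. Independently sample $u_1,\dots,u_{N_2}$ from the law of $c_0$ given $w$, and $v_1,\dots,v_{N_2}$ from the law of $c_{2s}$ given $w$. Then, independently for each $(i,j)$, sample a walk $P_{ij}$ from the law of $P$ given the endpoints $u_i,v_j$.

Each $P_{ij}$ has the law of $P$ given $w$. If $i\ne i'$ and $j\ne j'$, then $P_{ij}$ and $P_{i'j'}$ are independent.

Let $g(u,v)$ be the probability that a walk with endpoints $u,v$ is good for $w$. Applying Jensen's inequality twice gives
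$$\Pr(\text{all }P_{ij}\text{ are good})=\mathbb E\prod_{i,j}g(u_i,v_j)\ge(\mathbb Eg)^{N_2^2}\ge2^{-N_2^2}.\tag{4}$$

Insert a common neighbour, chosen by a fixed rule, between each two consecutive terms of $P_{ij}$. This gives a sequence $\widehat P_{ij}$ of $4s+1$ elements of $E_2$ in which consecutive terms are neighbours.

Let $i\ne i'$ and $j\ne j'$, and condition on $P_{ij}$. By (2), the neighbours of the terms of $\widehat P_{ij}$ make up a fraction $O(n^{-\alpha})$ of $E_2$. The unconditioned stationary walk visits this set with probability $O(n^{-\alpha})$. Hence the probability that $P_{i'j'}$ is good and visits this set is $O(n^{-\alpha/2})$.

There are boundedly many such pairs of indices. By (4), for large $n$ there is therefore an outcome in which no term of $P_{i'j'}$ is a neighbour of a term of $\widehat P_{ij}$ whenever $i\ne i'$ and $j\ne j'$.

Let $x^k_{ij}=a(c)$, where $c$ is the $k$-th term of $\widehat P_{ij}$ and $0\le k\le4s$. Conditions 1 and 2 of Lemma 3.4 hold by construction. Condition 3 holds because $\sim$ is symmetric and one of any two consecutive positions belongs to the original walk. This contradicts Lemma 3.4. ∎

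## 6. Proof of Theorem 3

It suffices to show that any sequence of configurations satisfying the hypotheses has a subsequence along which, for suitable $a$ and $i$, the set $\{c\in G:a\in X_{b_i}\}$ is wide. Here and below $c=(b_1,\dots,b_r)$.

We may assume $V=M^m$. For general $V$, apply this case to the images of the $X_b$ in $M^m$, and then apply the pigeonhole principle in one fibre.

We prove the following by induction on $k=0,\dots,m$.

> Along a subsequence there are points $a_1,\dots,a_k$, a set $S\subseteq[r]$ of size $r-k$, and a wide set $E\subseteq G$ such that, for every $c\in E$, the set $\bigcap_{j\in S}X_{b_j}$ contains a tuple beginning with $(a_1,\dots,a_k)$.

The case $k=0$ is the hypothesis. Suppose the statement holds for some $k<m$, so that $|S|\ge2$. Fix $i_0\in S$. For $i\in[r]$, put $S_i=S\setminus\{i\}$ if $i\in S$, and $S_i=S\setminus\{i_0\}$ otherwise. Define
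$$Y_{p_i(c)}=\Big\{x\in M:\ (a_1,\dots,a_k,x)\text{ extends to a tuple in }\bigcap_{j\in S_i}X_{b_j}\Big\}.$$

Since $i\notin S_i$, this set depends only on the face $p_i(c)$. All these sets are instances of one formula that does not depend on $n$. For $c\in E$, the $r$ sets $Y_{p_i(c)}$ have a common point, by the induction hypothesis.

Proposition 5.1 now gives a point $a_{k+1}$, an index $i$, and a wide set of edges on which $a_{k+1}\in Y_{p_i(c)}$. This is the statement for $k+1$, with $S_i$ in place of $S$.

When $k=m$, the set $S$ is still nonempty, because $r>m$. Take $a=(a_1,\dots,a_m)$ and any $i\in S$. ∎

## 7. Proof of Theorem 1

Suppose the theorem fails. Then there is $\varepsilon\in(0,1)$ such that, for arbitrarily large $n$, some $\varphi$-sets $X_1,\dots,X_n$ cut $V$ into at least $n^{m+\varepsilon}$ atoms. Take $D$ from (F2) for $\varphi$.

We will construct an expanding hypergraph and sets $X_b\triangle X_{\sigma(b)}$ that violate Theorem 3.

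### Free sets

Put $X_0=\emptyset$ and $X_{-1}=V$. Call $S\subseteq[n]$ *free* if
$$\bigcap_{b\in S}\big(X_b\triangle X_{\sigma(b)}\big)\ne\emptyset$$
for every map $\sigma:S\to\{-1,0,\dots,n\}$ with $\sigma(b)<b$ for all $b$. The empty intersection is $V$.

Subsets of free sets are free. Taking $\sigma$ with values in $\{-1,0\}$ and using (F2a) shows that free sets have size at most $D$.

The next lemma is a standard-monomial argument, as in the theory of order shattering [2].

**Lemma 7.1.** *There are at least as many free sets as atoms.*

*Proof.* Let $h_b$ be the indicator function of $X_b$, and put $h_S=\prod_{b\in S}h_b$. The functions $h_S$, for $S\subseteq[n]$, span the space of real functions on $V$ that are constant on atoms.

If $S$ is not free, then $\prod_{b\in S}(h_b-h_{\sigma(b)})=0$ for some admissible $\sigma$. Expand this product using $h_0=0$, $h_{-1}=1$ and $h_b^2=h_b$. This expresses $h_S$ as a linear combination of functions $h_{S'}$ with $\sum_{b\in S'}b<\sum_{b\in S}b$. By induction, the $h_S$ with $S$ free already span the space. ∎

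### An expanding hypergraph of free sets

Let $F_k$ be the number of free sets of size $k$. By Lemma 7.1, some $k\le D$ has $F_k\ge n^{m+\varepsilon}/(D+1)$. Since $F_j\le n^j$ for all $j$, for large $n$ we have $k>m$ and $F_k/F_m\ge n^{\varepsilon/2}$. So, with $\beta=\varepsilon/(4D)$, there is an $r$ such that
$$m<r\le D,\qquad F_r\ge n^{2\beta}F_{r-1}.$$
Pass to a subsequence on which $r$ is constant, and put $\gamma=\beta/r$.

Let $G_0\subseteq[n]^r$ consist of all orderings of free sets of size $r$. Then $|G_0|=r!\,F_r$ and $|\partial G_0|\le r!\,F_{r-1}$. Choose a nonempty $G\subseteq G_0$ that minimizes $|\partial G|/|G|^{1-\gamma}$. This is the usual extremal way of finding an expander; compare [23].

By minimality, $G$ is $\gamma$-expanding. Moreover,
$$\frac{|\partial G|}{|G|}\le\frac{|\partial G|}{|G|^{1-\gamma}}\le\frac{|\partial G_0|}{|G_0|^{1-\gamma}}\le n^{-2\beta}n^{r\gamma}=n^{-\beta}.$$

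Let $\mu$ be the law of $b_i$, where $(b_1,\dots,b_r)\in G$ and $i\in[r]$ are independent and uniform. Distinct edges with the same $i$-th entry have distinct $i$-th faces. Hence
$$\mu(b)\le|\partial G|/|G|\le n^{-\beta}\qquad\text{for all }b\in[n].\tag{5}$$

### Small symmetric differences

The next lemma is a weighted variant of the low-crossing constructions of Chazelle and Welzl [8]. Put $\rho=n^{-\beta/(2D)}$.

**Lemma 7.2.** *For large $n$ there is a map $\sigma$ on $[n]$ with $0\le\sigma(b)<b$ such that*
$$\mu\{b:a\in X_b\triangle X_{\sigma(b)}\}\le3\rho\qquad\text{for every }a\in V.$$

*Proof.* It suffices to consider $a$ in a set $A$ of representatives of the atoms. By (F2b), $|A|\le(n+1)^D$.

Let $\nu$ be any probability measure on $A$. By (F2c), divide $[n]$ into at most $n^{\beta/2}$ classes so that $\nu(X_b\triangle X_{b'})\le\rho$ within each class. If $b$ is the least element of its class, put $\sigma(b)=0$. Otherwise let $\sigma(b)$ be that least element. By (5),
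$$\Pr_{a\sim\nu,\ b\sim\mu}\big(a\in X_b\triangle X_{\sigma(b)}\big)\le\rho+n^{-\beta/2}\le2\rho.$$

By the minimax theorem there is a random $\sigma$ such that
$$\sum_b\mu(b)\Pr_\sigma\big(a\in X_b\triangle X_{\sigma(b)}\big)\le2\rho\qquad\text{for every }a\in A.$$
This condition involves only the individual laws of the $\sigma(b)$, so we may take them independent.

By (5), $\sum_b\mu(b)^2\le n^{-\beta}$. Hoeffding's inequality shows that a given $a$ violates the required bound with probability at most
$$\exp(-2\rho^2n^\beta)\le\exp(-2n^{\beta/2}).$$
A union bound over $A$ finishes the proof. ∎

### Conclusion

Take $\sigma$ from Lemma 7.2 and put $X'_b=X_b\triangle X_{\sigma(b)}$. These sets are instances of a single formula that depends only on $\varphi$. Every edge of $G$ is an ordering of a free set, so
$$X'_{b_1}\cap\dots\cap X'_{b_r}\ne\emptyset\qquad\text{for all }(b_1,\dots,b_r)\in G.$$
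Theorem 3, with $\eta=\beta/(4D)$, gives $a\in V$ such that
$$\mu\{b:a\in X'_b\}\ge n^{-\beta/(4D)}/r.$$
For large $n$ this exceeds $3\rho$, contradicting Lemma 7.2. Theorem 1 follows. ∎

## 8. Consequences and sharpness

*Proof of Corollary 2.* (1) Theorem 1 and the lower bound in §1 show that dp-minimality implies $\mathrm{vc}^T(m)=m$ for all $m$. This implies $\mathrm{vc}^T(1)<2$, which implies dp-minimality by the observation of Dolich, Goodrick and Lippel recalled in §1.

(2) The listed theories are dp-minimal. See [9] for $\mathbb Q_p$ and VC-minimal theories, [3] for the subanalytic expansion, and [16] for the other valued fields. By $p$-adic cell decomposition, a definable set of dimension $m\ge1$ is a finite union of definable sets that inject definably into $\mathbb Q_p^m$. Naming parameters preserves dp-minimality, so Theorem 1 applies with $V=X$. A set of dimension $0$ is finite, and then the claim is trivial.

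(3) Let $T$ be the common theory of the class. Its models are monadically NIP, hence dp-minimal [7]. Theorem 1 allows $T$ to be incomplete, so its constant is uniform over the class. ∎

The exponent $m$ is optimal. The following standard example shows that the error term cannot be improved in general either.

**Proposition 8.1.** *For every function $\varepsilon(n)\to0$ there is a graph with dp-minimal theory whose adjacency formula satisfies $\pi^*(n)\ge n^{1+\varepsilon(n)}$ for infinitely many $n$.*

*Proof.* For each $g\ge3$ and all large $n$, the deletion method gives an $n$-vertex graph of girth greater than $g$ with at least $n^{1+1/(2g)}$ edges. Choose one such graph for each $g$, with $n_g\ge g$ vertices and $\varepsilon(n_g)<1/(2g)$. Subdivide every edge once and take the disjoint union.

Each subdividing vertex has its own neighbourhood among the original vertices. This gives the lower bound at $n=n_g$.

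For each $\ell$, only finitely many of the chosen finite graphs contain a cycle of length at most $\ell$. So the union is nowhere dense. It is therefore monadically stable [1], and hence dp-minimal [7]. ∎

Two questions remain open here. One is whether the $\varepsilon$ can be removed for $\mathbb Q_p$ in particular. The other is whether VC-density is bounded by dp-rank in arbitrary theories [12, Open Question 1.1]; the arguments of §3 use rank one.
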